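\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[Lemma]{Remark}
\newtheorem{exmp}[Lemma]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Nonlocal $p$-Laplace operators with general kernels]{Hopf's lemma and fine boundary regularity for nonlocal $p$-Laplace operators with general kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Hopf's lemma and optimal $C^s$ boundary regularity for nonlocal $p$-Laplace operators, $1<p<\infty$, whose kernels may be inhomogeneous, singular, and H\"older continuous in $x$. For homogeneous kernels with an arbitrary nondegenerate spectral measure we show that $u/d^s$ is H\"older continuous up to the boundary, which answers a question of Iannizzotto. The starting point is a conservation law for one-dimensional solutions.
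\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

Let $n\ge1$, $0<s<1$, $1<p<\infty$ and $g(t)=|t|^{p-2}t$. We study the operators
\[
L_au(x)=P.V.\int_{\R^n}g\big(u(x)-u(x+z)\big)\,a(x,z)\,\nu(\mathrm{d}z),
\]
in the weak sense described in Section \ref{s2}. Here $\nu$ is an even Borel measure on $\R^n\setminus\{0\}$ with
\begin{equation}\label{K}
\Lambda^{-1}r^{-sp}\le\nu(\{z:z\cdot e>r\})\le\Lambda r^{-sp}\qquad\text{for all }e\in S^{n-1},\ r>0,
\end{equation}
and $a$ is a Borel function with
\begin{equation}\label{A}
\Lambda^{-1}\le a\le\Lambda,\qquad a(x,z)=a(x+z,-z),\qquad |a(x,z)-a(y,z)|\le\Lambda|x-y|^\alpha,
\end{equation}
where $\Lambda\ge1$ and $0<\alpha\le1$. The fractional $p$-Laplacian is the case $a=1$, $\nu=|z|^{-n-sp}\mathrm{d}z$. Condition \eqref{K} holds for every even kernel comparable to $|z|^{-n-sp}$. It also holds for every \emph{homogeneous} measure
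\begin{equation}\label{hom}
\nu(E)=\int_{S^{n-1}}\int_0^\infty \mathbf 1_E(r\vartheta)\,\frac{\mathrm{d}r}{r^{1+sp}}\,\varsigma(\mathrm{d}\vartheta)
\end{equation}
whose spectral measure $\varsigma$ is finite, even and not concentrated on a hyperplane through the origin. An example is the sum of the one-dimensional fractional $p$-Laplacians along the coordinate axes.

Throughout, $\Omega$ is a bounded connected open set of class $C^{1,\alpha}$ and $d(x)=\dist(x,\R^n\setminus\Omega)$. We are interested in the boundary behavior of the solution of
\begin{equation}\label{D}
\begin{cases}L_au=f,&x\in\Omega,\\ u=0,&x\in\R^n\setminus\Omega,\end{cases}\qquad f\in L^\infty(\Omega).
\end{equation}

For $p=2$ this is well understood. Ros-Oton and Serra proved that $u\in C^s$ and that $u/d^s$ is H\"older continuous, first for the fractional Laplacian \cite{RS14} and then for homogeneous measures \cite{RS16,RS17}. Optimal regularity and Hopf's lemma were obtained by Ros-Oton and Weidner \cite{RW} for inhomogeneous kernels comparable to $|z|^{-n-2s}$, by Kim and Weidner \cite{KW} for H\"older continuous coefficients, and by Grube and Ros-Oton \cite{GR} for general translation invariant operators of order $2s$.

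For $p\ne2$, the corresponding results that we know of concern the fractional $p$-Laplacian itself. They are due to Iannizzotto, Mosconi and Squassina \cite{IMS16,IMS20} and to Iannizzotto and Mosconi \cite{IM24,IM26}. In his survey, Iannizzotto \cite[Problem 3.7]{I} asks for conditions on the kernel under which $u/d^s$ remains H\"older continuous in the nonlinear case, and he singles out the class \eqref{hom}. We settle this problem. Our first result provides the barriers. We write $[\,\cdot\,]_s$ for the global $C^s$ seminorm.

\begin{Theorem}[Half-space solutions]\label{t1}
Let $a$ be independent of $x$, and let $e\in S^{n-1}$. There is a nondecreasing function $b$ on $\R$ such that
\[
[b]_s\le1,\qquad c_*t_+^s\le b(t)\le t_+^s,\qquad L_a\big(b(x\cdot e)\big)=0\ \text{ locally in }\{x\cdot e>0\},
\]
where $c_*=c_*(s,p,\Lambda)>0$.
\end{Theorem}

We call such a function a \emph{profile}. The idea of the proof comes from Li and Zhang \cite{LZ}, who showed for $p>2$ that the fractional $p$-Laplacian of $(1-|x|^2)_+^s$ is bounded in the ball. They reduce the coefficient of the singular term to a one-dimensional integral. This integral vanishes because, after a change of variable, the jumps to the left and to the right combine into an exact derivative \cite[(3.3)]{LZ}. Their identity expresses that $t_+^s$ solves the homogeneous one-dimensional equation on $(0,\infty)$, a fact proved for all $p>1$ in \cite[Lemma 3.1]{IMS16}. Thus $t_+^s$ is a profile whenever $a\nu$ is homogeneous.

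For a general kernel there is no explicit solution, but the exact derivative survives. If the value of a monotone solution is taken as the independent variable, the equation says that a certain positive flux is constant, and this forces the growth $t^s$. For $p=2$, a profile was constructed in \cite{RW} by means of a free boundary problem. The use of a non-explicit profile in place of $t_+^s$ is taken from that paper.

Our second result is Hopf's lemma.

\begin{Theorem}[Hopf]\label{t2}
Let $u\ge0$ be bounded in $\R^n$ and continuous in $\Omega$, and suppose that $L_au+c_1u^{p-1}\ge0$ locally in $\Omega$ for some constant $c_1\ge0$. Then either $u\equiv0$ in $\Omega$, or $u\ge c\,d^s$ in $\Omega$ for some $c>0$.
\end{Theorem}

For the fractional $p$-Laplacian under an interior ball condition, see Del Pezzo and Quaas \cite{DQ} and \cite{LZ}. For boundary Harnack inequalities for that operator in flat domains, see Nystr\"om \cite{N}.

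The third result is the global H\"older regularity of solutions. By Theorem \ref{t2}, the exponent is optimal for every operator in our class.

\begin{Theorem}[Optimal regularity]\label{t3}
The solution of \eqref{D} belongs to $C^s(\R^n)$, and
\[
\|u\|_{C^s(\R^n)}\le C\|f\|_{L^\infty(\Omega)}^{1/(p-1)},\qquad C=C(n,s,p,\alpha,\Lambda,\Omega).
\]
\end{Theorem}

For $p\neq2$ and kernels comparable to $|z|^{-n-sp}$, earlier boundary estimates give a small H\"older exponent; see Korvenp\"a\"a, Kuusi and Palatucci \cite{KKP} and Kim, Lee and Weidner \cite{KLW}. Byun, Kim and Song \cite{BKS} reach every exponent below $s$ for fractional $p$-Laplace equations in sufficiently flat domains.

For the last result, let $\nu_e$ be the image of $\nu$ under $z\mapsto z\cdot e$, restricted to $\R\setminus\{0\}$. We add the hypothesis
\begin{equation}\label{K2}
\nu_e(\mathrm{d}t)\ge\Lambda^{-1}|t|^{-1-sp}\dd t\qquad\text{for all }e\in S^{n-1}.
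\end{equation}
For a suitable $\Lambda$, it holds for all kernels comparable to $|z|^{-n-sp}$ and for all measures \eqref{hom}. A \emph{frozen coefficient} at $x_0$ is an even Borel function $\bar a(z)$ with $\Lambda^{-1}\le\bar a\le\Lambda$ and $|\bar a(z)-a(x_0,z)|\le\Lambda|z|^\alpha$. By \eqref{A}, the even part of $a(x_0,\cdot)$ is one.

\begin{Theorem}[Fine boundary regularity]\label{t4}
Assume \eqref{K2}, and let $u$ solve \eqref{D} with $\|f\|_{L^\infty(\Omega)}\le1$. There are $\sigma>0$ and $C$, depending only on $n,s,p,\alpha,\Lambda,\Omega$, with the following properties.
\begin{itemize}
\item[(a)] Let $x_0\in\partial\Omega$ have inner normal $e$, let $\bar a$ be a frozen coefficient at $x_0$, and let $b$ be a profile for $L_{\bar a}$ and $e$. Then there is $q\in[-C,C]$ such that
\[
|u(x)-q\,b((x-x_0)\cdot e)|\le C|x-x_0|^{s+\sigma}\qquad\text{for all }x\in\R^n.
\]
\item[(b)] Suppose that $\nu$ is of the form \eqref{hom} and that at each boundary point there is a frozen coefficient which is homogeneous of degree zero. Then $\|u/d^s\|_{C^\sigma(\overline\Omega)}\le C$.
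\end{itemize}
\end{Theorem}

Part (b) with $a=1$ answers the question in \cite{I} for every nondegenerate spectral measure. It also covers the kernels $A(x,y)|x-y|^{-n-sp}$ with $A$ symmetric, H\"older continuous and between two positive constants.

\begin{remark}
For every $p$, the conclusion of (b) can fail without homogeneity; see Example \ref{ex}. We do not determine the best $\sigma$, and for $p=2$ better exponents are known in the cases treated in \cite{RS16,RS17,RW}.
\end{remark}

The proofs use no interior regularity theory and no Harnack inequality. They rest on Theorem \ref{t1} and on a comparison principle in thin sets, which allows one-dimensional barriers to be used in curved domains.

Section \ref{s2} contains the notation and this comparison principle. Theorem \ref{t1} is proved in Section \ref{s3}, Hopf's lemma in Section \ref{s4}, the global regularity in Section \ref{s5}, and Theorem \ref{t4} in Section \ref{s6}. The example is in the appendix. The letters $c,C$ stand for positive constants that depend only on the data and may change at each occurrence.

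\section{Preliminaries}\label{s2}

Put $\Delta_zu(x)=u(x+z)-u(x)$ and $\bar p=\max\{p,2\}$. From \eqref{K} we get $\nu(\{|z|>r\})\le Cr^{-sp}$. Therefore
\begin{equation}\label{mom}
\int_{|z|\le r}|z|^t\dd\nu\le C_tr^{t-sp}\quad(t>sp),\qquad \int_{|z|>r}|z|^t\dd\nu\le C_tr^{t-sp}\quad(0\le t<sp),
\end{equation}
and there is $\kappa\ge2$ such that
\begin{equation}\label{ann}
\nu(\{z\cdot e>r,\ |z|\le\kappa r\})\ge cr^{-sp}\qquad\text{for all }e\in S^{n-1},\ r>0.
\end{equation}
We shall also use the elementary inequality
\begin{equation}\label{g}
c(|\xi|+|t|)^{p-2}|t|\le|g(\xi+t)-g(\xi)|\le C(|\xi|+|t|)^{p-2}|t|.
\end{equation}

\emph{Weak solutions.} Let $\X$ be the space of $\varphi\in L^p(\R^n)$ with $\iint|\Delta_z\varphi|^p\dd\nu\dd x<\infty$, with its natural norm. For a bounded measurable set $D$, let $\X_0(D)$ consist of the $\varphi\in\X$ that vanish a.e.\ outside $D$. Set
\[
\E_a(u,\varphi)=\frac12\iint g(\Delta_zu(x))\,\Delta_z\varphi(x)\,a(x,z)\,\nu(\mathrm{d}z)\dd x .
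\]
The measure $a\dd\nu\dd x$ is invariant under $(x,z)\mapsto(x+z,-z)$. The solution of \eqref{D} is the unique $u\in\X_0(\Omega)$ with $\E_a(u,\varphi)=\int f\varphi$ for all $\varphi\in\X_0(\Omega)$. It is obtained by minimizing a strictly convex functional, which is coercive because $\nu(\{|z|>\operatorname{diam}\Omega\})>0$.

We say that $u$ has \emph{finite energy on $D$} if $|u|\le C(1+|x|)^s$ in $\R^n$ and $\int_D\int_{|z|\le1}|\Delta_zu|^p\dd\nu\dd x<\infty$. Then $\E_a(u,\cdot)$ is continuous on $\X_0(D)$. We write $L_au\le f$ \emph{in $D$} if moreover $\E_a(u,\varphi)\le\int f\varphi$ for all $0\le\varphi\in\X_0(D)$, and similarly for $\ge$. \emph{Locally} in an open set means in each of its relatively compact subsets. Since mollifications converge in $\X$, smooth test functions suffice for local inequalities. Inequalities between functions are meant almost everywhere. As $g$ is increasing,
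\begin{equation}\label{mon}
\E_a(w,\varphi)\ge\E_a(v,\varphi)\qquad\text{for }\varphi=(w-v)_+ .
\end{equation}

\emph{Scaling.} If $L_au=f$, then $u(\lambda x)/(M\lambda^s)$ solves the equation with measure $\lambda^{sp}\nu(\lambda\,\cdot)$, coefficient $a(\lambda x,\lambda z)$ and right-hand side $\lambda^sM^{1-p}f(\lambda x)$. Conditions \eqref{K} and \eqref{K2} are preserved. So is \eqref{A}, if $\lambda\le1$ or if $a$ is independent of $x$.

\emph{Geometry.} Let $\bar d(x)=d(x)-\dist(x,\Omega)$ be the signed distance. If $0\in\partial\Omega$ and $e_n$ is the inner normal there, then
\begin{equation}\label{G}
|\bar d(x)-x_n|\le C|x|^{1+\alpha}\qquad\text{for all }x\in\R^n,
\end{equation}
with $C$ independent of the boundary point.

\begin{Lemma}\label{l1}
Let $\varphi\in L^1(\R^n)$ and $\omega(z)=\int(\varphi(x)-\varphi(x+z))_+\dd x$. If
\[
\int_{|z|\le1}|z|^{s(p-1)}\big(\omega(z)-Z|z|^s\big)_+\dd\nu\le Z,
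\]
then $\omega(h)\le CZ|h|^s$ for all $|h|\le1$.
\end{Lemma}

\begin{proof}
Given $0<|h|\le1$, take $e=h/|h|$ and $r=|h|/\kappa^2$. By \eqref{ann} and the hypothesis, there is $z$ with $z\cdot e>r$, $|z|\le\kappa r$ and $\omega(z)\le CZr^s$. Then $|h-z|^2\le(1-\kappa^{-2})|h|^2$. Repeat with $h-z$ in place of $h$. Since $\omega$ is subadditive and tends to $0$ at the origin, the claim follows by summing a geometric series.
\end{proof}

We now fix the exponents
\[
\gamma=\frac{s(1-s)}{6(\bar p+1)},\qquad\theta_0=\frac{\min\{s,\alpha\}}4,\qquad\beta=\frac{\gamma\theta_0(1-s)}4 .
\]
Given $\theta\in(0,\theta_0]$ and $r\in(0,1)$, we always write
\[
\rho=r^{1+\theta},\qquad \ell=r^{1+2\theta}.
\]
Note that $r^2\le\ell\le\rho$, that $r\le\rho^{1/2}$, that $\ell^s\le r^{\gamma\theta}\rho^s$, and that $r^{1+\alpha}=o(\ell)$ as $r\to0$.

\begin{Proposition}[Comparison principle in thin sets]\label{cp}
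Let $\theta\in(0,\theta_0]$ and $C_0\ge1$. There is $r_0=r_0(\theta,C_0,n,s,p,\alpha,\Lambda)>0$ with the following property. Let $r\le r_0$ and $M>0$, let $D\subset B_r$ be measurable, and let $a,a'$ satisfy \eqref{A}. Suppose that
\begin{itemize}
\item[(i)] $L_aw\le C_0M^{p-1}$ and $L_{a'}v\ge-C_0M^{p-1}$ in $D$;
\item[(ii)] $[v]_s\le M$, $w\le v$ in $B_r\setminus D$, and $w-v\le M|x|^s$ outside $B_r$;
\item[(iii)] there are $h$ with $|h|\le\rho$ and a positive integer $N\le r^{-\gamma\theta}$ such that, for every $x$, one of the points $x,x+h,\dots,x+Nh$ is not in $D$;
\item[(iv)] either $a=a'$, or for $x\in D$ and $|z|\le r$ we have $|a-a'|(x,z)\le C_0r^\alpha$ and
\begin{equation}\label{reg}
|\Delta_zv(x)|\le C_0M|z|^s(|z|/r^2)^\beta .
\end{equation}
\end{itemize}
Then $w\le v+Mr^{\gamma\theta}\rho^s$ in $B_{r/2}$.
\end{Proposition}

\begin{proof}
The proof is an $L^1$ form of De Giorgi's iteration.

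Step 1. Normalization. If $a\neq a'$, then \eqref{reg}, $[v]_s\le M$ and \eqref{mom} give $\int_{|z|\le r}|\Delta_zv(x)|^p\dd\nu\le CM^p\log(1/r)$ for $x\in D$. We rescale with $\lambda=\rho$ and the given $M$, and put
\[
R=r^{-\theta},\qquad\eps=R^{-3\gamma},\qquad\delta=\eps^{\bar p+1}=R^{-s(1-s)/2}.
\]
Now $D\subset B_R$, $[v]_s\le1$, $w-v\le|x|^s$ outside $B_R$, $|h|\le1$ and $N\le R^\gamma$. Since $\theta<\min\{s,\alpha\}$, for small $r_0$ we have $L_aw\le\delta$ and $L_{a'}v\ge-\delta$ in $D$, and
\begin{equation}\label{small}
\sup_{|z|\le R}|a-a'|(x,z)\le\delta,\qquad\int_{|z|\le R}|a-a'|\,|\Delta_zv(x)|^p\dd\nu\le\delta\qquad(x\in D).
\end{equation}
We must prove that $w\le v+R^{-\gamma}$ in $B_{R/2}$ when $R$ is large.

Let $\psi=(1-2^{-s})^{-1}(|x|^s-(R/2)^s)_+$. Then $\psi=0$ in $B_{R/2}$, $\psi\ge|x|^s$ outside $B_R$, and
\[
\pi:=|\Delta_z\psi(x)|\le C\min\{|z|^s,R^{s-1}|z|\}.
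\]
In particular $\pi\le C\delta|z|^s\le\eps|z|^s$ for $|z|\le\sqrt R$. For $k\ge0$ set
\[
\varphi=(w-v-\psi-k)_+\in\X_0(D),\qquad E=E_k=\{\varphi>0\},\qquad Y=Y_k=\int\varphi .
\]

Step 2. The energy inequality. Write $t=\varphi(x)-\varphi(x+z)$ and $\xi=v(x)-v(x+z)$, so that $|\xi|\le|z|^s$. By (i) and symmetry,
\[
\iint_{\{t>0\}}J\,t\dd\nu\dd x\le2\delta Y,\qquad J=a\,g(w(x)-w(x+z))-a'g(\xi).
\]
If $t>0$, then $x\in E$ and $w(x)-w(x+z)\ge\xi+t-\pi$. Hence
\begin{equation}\label{J}
J\ge a\,[g(\xi+t-\pi)-g(\xi)]-|a-a'|\,|\xi|^{p-1}.
\end{equation}
In particular $Jt\ge-C|z|^{s(p-1)}\varphi(x)$. So the region $|z|>\sqrt R$ contributes at least $-CR^{-s/2}Y\ge-C\delta Y$.

Let $|z|\le\sqrt R$. By \eqref{g}, we have $g(\xi+\eps y)-g(\xi)\ge c\eps^{\bar p-1}y^{p-1}$ whenever $y\ge|\xi|$. Together with \eqref{J} and \eqref{small}, this gives
\[
J\ge0\quad\text{if }t\ge\pi+\eps|\xi|,\qquad\quad J\ge c\eps^{\bar p-1}|z|^{s(p-1)}\quad\text{if }t\ge2\eps|z|^s .
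\]
If $0<t<\pi+\eps|\xi|$, the bracket in \eqref{J} is negative only when $t<\pi$, so that
\[
Jt\ge-C|z|^{s(p-1)}\pi-|a-a'|\,|\xi|^p .
\]
By \eqref{mom} and \eqref{small}, the integral of the right-hand side over $x\in E$, $|z|\le\sqrt R$ is at least $-C\delta|E|$. We conclude that
\[
\int_{|z|\le1}|z|^{s(p-1)}\int(t-2\eps|z|^s)_+\dd x\dd\nu\le C\eps^2(|E|+Y).
\]
The inner integral is at least $(\omega(z)-2\eps|z|^s|E|)_+$, with $\omega$ as in Lemma \ref{l1}. That lemma gives
\[
\omega(z)\le C(\eps|E|+\eps^2Y)|z|^s\qquad\text{for all }|z|\le1 .
\]

Step 3. Iteration. By (iii), $\varphi(x)\le\sum_{j<N}(\varphi(x+jh)-\varphi(x+(j+1)h))_+$. Thus
\[
Y\le N\omega(h)\le CN(\eps|E|+\eps^2Y).
\]
Since $N\eps^2\le R^{-5\gamma}$, we obtain $Y\le CR^{-2\gamma}|E|$, and then $\omega(z)\le C\eps|E||z|^s$ for $|z|\le1$. If $2|E|\le|B_1|$, average this over a ball $B$ centered at $0$ with $|B|=2|E|$. For each $x$, at least half of the $z\in B$ satisfy $x+z\notin E$. So the mean of $\omega$ over $B$ is at least $Y/2$, and $Y\le C\eps|E|^{1+s/n}$. In all cases,
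\[
Y_k\le C_1R^{-2\gamma}|E_k|\min\{1,|E_k|^{s/n}\}.
\]
As $\tau|E_{k+\tau}|\le Y_k$, the measure $|E_k|$ is at least halved when $k$ increases by $2C_1R^{-2\gamma}\min\{1,|E_k|^{s/n}\}$. Starting from $k=0$, where $|E_0|\le CR^n$, these increments add up to at most $CR^{-2\gamma}\log R\le R^{-\gamma}$. Hence $|E_k|=0$ for $k=R^{-\gamma}$.
\end{proof}

The proposition can be used to compare a solution with its own translate.

\begin{Lemma}\label{l2}
Let $\theta$, $C_0\ge\Lambda$ and $r\le r_0$ be as above. Let $|h|\le\rho$, $\tau\ge0$, $[u]_s\le M$ and $D_0\subset B_r$. Suppose that $|L_au|\le C_0M^{p-1}$ in $D_0$ and in $D_0+h$, and that $|\Delta_hu|\le\tau$ in $B_r\setminus D_0$. If $a$ depends on $x$, suppose also that $u$ satisfies \eqref{reg} for $x\in D_0$, $|z|\le r$. Then
\[
|\Delta_hu|\le\tau+3Mr^{\gamma\theta(1-s)}\rho^s\qquad\text{in }B_{r/2}.
\]
\end{Lemma}

\begin{proof}
Let $N=\lfloor r^{-\gamma\theta}\rfloor$, $k=MN^{s-1}\rho^s$ and $D=D_0\cap\{\Delta_hu>\tau+k\}$. If $x,x+h,\dots,x+(N-1)h$ all belonged to $D$, then $\Delta_{Nh}u(x)>Nk\ge M|Nh|^s$, which is impossible. So (iii) holds. Apply Proposition \ref{cp} to $w=u(\cdot+h)$, whose coefficient is $a(\cdot+h,\cdot)$, and to $v=u+\tau+k$. Then do the same with $-u$.
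\end{proof}

\begin{Lemma}\label{l3}
Let $[u]_s\le M$ and $|L_au|\le M^{p-1}$ in $B_1$. If $a$ depends on $x$, suppose also that $|\Delta_zu(x)|\le2M|z|^{s+\beta}$ for $x\in B_{1/2}$ and all $z$. Then $|\Delta_hu(0)|\le CM|h|^{s+2\beta}$ for all $h$.
\end{Lemma}

\begin{proof}
For small $|h|$, use Lemma \ref{l2} with $\theta=\theta_0$, $\rho=|h|$, $D_0=B_r$ and $\tau=0$. Note that $r^{\gamma\theta_0(1-s)}=r^{4\beta}\le\rho^{2\beta}$. For the other $h$, use $[u]_s\le M$.
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{s3}

Let $\mu=(a\nu)_e$. This is an even measure on $\R\setminus\{0\}$, and $\mu((r,\infty))$ is comparable to $r^{-sp}$. We denote by $\E^\mu$ the one-dimensional form with measure $\mu$ and coefficient $1$.

\subsection{$\mathbf{n=1}$}
We construct $b$ with $\E^\mu(b,\varphi)=0$ for all $\varphi\in C_c^\infty(0,\infty)$. There are four steps.

Step 1. An approximate problem. For $0<\eps<1$, define a finite measure by
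\[
\int\phi\dd\mu_\eps=\frac1\eps\int_1^{1+\eps}\int_{|t|>\eps}\phi(\tau t)\,\mu(\mathrm{d}t)\dd\tau .
\]
It has an even density $k\in L^1(\R)$, and $\bar k(r):=\int_r^\infty k$ is comparable to $\max\{r,\eps\}^{-sp}$ for $r\ge0$. For a nondecreasing $w:\R\to[0,1]$, let $Sw(x)$ be the unique $m\in[0,1]$ with
\[
\int g(m-w(y))\,k(y-x)\dd y=0 .
\]
The function $Sw$ is continuous and nondecreasing, and $S$ preserves order. Let $T=1/\eps$ and $w_0=\mathbf 1_{[T,\infty)}$. Put $w_{j+1}=Sw_j$ in $(0,T)$ and $w_{j+1}=w_0$ elsewhere. The $w_j$ increase to a nondecreasing function $w$. By dominated convergence $w=Sw$ in $(0,T)$, so $w$ is continuous there.

Step 2. The conservation law. For $0<\xi<\zeta<1$ and $0\le m\le1$, put
\begin{gather*}
X(\xi)=\inf\{x:w(x)\ge\xi\}\in[0,T],\qquad W(\xi,\zeta)=g'(\zeta-\xi)\,\bar k\big(X(\zeta)-X(\xi)\big),\\
\Phi(m)=\int_0^m\!\!\int_m^1W(\xi,\zeta)\dd\zeta\dd\xi .
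\end{gather*}
The function $W$ is positive and integrable. By Fubini's theorem, $\Phi$ is absolutely continuous, and for a.e.\ $m$
\begin{equation}\label{flux}
\Phi'(m)=\int_m^1W(m,\zeta)\dd\zeta-\int_0^mW(\xi,m)\dd\xi=\int g(w(y)-m)\,k(y-X(m))\dd y .
\end{equation}
The second equality is the layer-cake formula, applied separately on $\{y>X(m)\}$, where $w\ge m$, and on $\{y<X(m)\}$, where $w<m$. Thus $\Phi'(m)$ has the sign of $Sw(X(m))-m$.

Let $m_0=w(0+)=Sw(0)$ and $m_1=w(T-)=Sw(T)$. For $m<m_0$ we have $X(m)=0$ and $\Phi'>0$. For $m>m_1$ we have $X(m)=T$ and $\Phi'<0$. For $m_0<m<m_1$ we have $Sw(X(m))=w(X(m))=m$ and $\Phi'=0$. Hence, with $\Phi_*=\max\Phi>0$,
\begin{equation}\label{cons}
\Phi(w(x))=\Phi_*\qquad\text{for all }x\in(0,T).
\end{equation}

Step 3. Two-sided bounds. Let $x<y$, and let $m$ be the midpoint of $[w(x),w(y)]$. If $w(x)<\xi<m<\zeta<w(y)$, then $x\le X(\xi)\le X(\zeta)\le y$. Therefore
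\[
\Phi_*\ge\Phi(m)\ge c\,\bar k(y-x)\,(w(y)-w(x))^p,
\]
and so
\begin{equation}\label{up}
w(y)-w(x)\le C\Phi_*^{1/p}\max\{y-x,\eps\}^s .
\end{equation}
Next let $\eps\le t<T$, and integrate \eqref{cons} over $x\in(0,t)$. The inequalities $\xi<w(x)<\zeta$ imply $\xi<w(t)$ and $X(\xi)\le x\le X(\zeta)$. Hence
\[
t\,\Phi_*\le\int_0^{w(t)}\!\!\int_\xi^1W(\xi,\zeta)\min\{X(\zeta)-X(\xi),t\}\dd\zeta\dd\xi .
\]
Fix $\xi$ and let $r_j=2^j\eps$, $j\ge0$. If $X(\zeta)-X(\xi)\le r_j$, then by \eqref{up}
\[
\zeta-\xi\le w(X(\zeta)+r_j)-w(X(\xi)-r_j)\le C\Phi_*^{1/p}r_j^s .
\]
Split the inner integral according to the least such $j$. It is at most
\[
C\sum_{j\ge0}r_j^{-sp}\min\{r_j,t\}\big(\Phi_*^{1/p}r_j^s\big)^{p-1}\le C\Phi_*^{(p-1)/p}\,t^{1-s}.
\]
This proves
\begin{equation}\label{low}
w(t)\ge c\,\Phi_*^{1/p}t^s\qquad\text{for }\eps\le t<T .
\end{equation}

Step 4. The limit. By \eqref{up}, the functions $b_\eps=\Phi_*^{-1/p}w$ converge locally uniformly, along a sequence $\eps\to0$, to a nondecreasing $b$ with $[b]_s\le C$ and $b=0$ on $(-\infty,0]$. By \eqref{low}, $b(t)\ge ct^s$ for $t>0$.

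Let $\varphi\in C_c^\infty(0,\infty)$. For small $\eps$, multiplying the equation $w=Sw$, in its integral form, by $\varphi$ and symmetrizing gives $\E^{\mu_\eps}(b_\eps,\varphi)=0$. For $|t|>\eps$ and $1\le\tau\le2$,
\[
\int|\Delta_{\tau t}b_\eps|^{p-1}|\Delta_{\tau t}\varphi|\dd x\le C|t|^{s(p-1)}\min\{|t|,1\},
\]
and the right-hand side is $\mu$-integrable. By dominated convergence, $\E^\mu(b,\varphi)=0$. Finally we divide $b$ by $[b]_s$.

\subsection{$\mathbf{n\ge2}$}
Take coordinates with $e=e_n$. Let $V$ be a function on $\R$ with $[V]_s<\infty$, let $\varphi\in C_c^\infty(\R^n)$, and put $\bar\varphi(t)=\int\varphi(x',t)\dd x'$. Integrating first in $x'$ gives
\begin{equation}\label{lift}
\E_a(V(x_n),\varphi)=\E^\mu(V,\bar\varphi).
\end{equation}
Moreover, since $b$ is monotone, $\int_D|\Delta_zb(x_n)|^p\dd x\le C_D|z|^{s(p-1)+1}$ for bounded $D$ and $|z|\le1$, in any dimension. So $b(x_n)$ has finite energy on bounded sets, and Theorem \ref{t1} follows. \qed

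\medskip
Lemma \ref{l3} and scaling show that every profile satisfies
\begin{equation}\label{breg}
|b(t+\tau)-b(t)|\le C|\tau|^s\min\{1,|\tau|/t\}^\beta\qquad(t>0,\ \tau\in\R).
\end{equation}
Also, by \eqref{lift}, every profile solves the one-dimensional equation.

From now on, once an origin and a direction $e_n$ are chosen, $\bar a$ denotes a frozen coefficient at the origin and $b$ a profile for $L_{\bar a}$ and $e_n$. We have $|a(x,z)-\bar a(z)|\le2\Lambda r^\alpha$ for $|x|,|z|\le r$. Together with \eqref{breg}, this gives hypothesis (iv) of Proposition \ref{cp}, with $a'=\bar a$, whenever
\[
v=Ab(x_n+t_0)+\text{const},\qquad |A|\le M,\qquad x_n+t_0\ge\ell/2\ \text{ on }D.
\]

\section{Hopf's lemma}\label{s4}

In this section and the next, $\theta=\theta_0$. The following lemma carries a lower bound from one scale to the next.

\begin{Lemma}\label{l4}
Let $u\ge0$ in $\R^n$ satisfy $L_au+c_1u^{p-1}\ge0$ in $B_r\cap\{x_n>\ell\}$. Suppose that $u\ge Ab(x_n)$ in $B_r\cap\{x_n\ge\rho\}$, where $A>0$. If $r$ is small, depending only on the data and $c_1$, then
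\[
u\ge(1-Cr^{\gamma\theta})Ab(x_n)\qquad\text{in }B_{r/2}\cap\{x_n\ge\rho/4\}.
\]
\end{Lemma}

\begin{proof}
We apply Proposition \ref{cp} with $M=A$ and
\[
w=-u,\qquad v=Ab(\ell)-Ab(x_n),\qquad D=\{x\in B_r:\ \ell<x_n<\rho,\ u<Ab(x_n)\}.
\]
In $D$ we have $L_aw\le c_1A^{p-1}$ and $L_{\bar a}v=0$. In $B_r\setminus D$, either $x_n\le\ell$ and $w\le0\le v$, or $u\ge Ab(x_n)$. So $w\le v$ there. Everywhere, $w-v\le A|x|^s$. Hypothesis (iii) holds with $h=\rho e_n$ and $N=1$. We obtain
\[
u\ge Ab(x_n)-A\ell^s-Ar^{\gamma\theta}\rho^s\qquad\text{in }B_{r/2}.
\]
It remains to note that $\ell^s\le r^{\gamma\theta}\rho^s$, and that $b(x_n)\ge c\rho^s$ for $x_n\ge\rho/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Assume $u\not\equiv0$ in $\Omega$. We first show that $u>0$ in $\Omega$. If not, since $\Omega$ is connected, there is a ball $B\Subset\Omega$ with $u>0$ in $B$ and $u(x_0)=0$ at some $x_0\in\partial B$. Let $e_n$ be the inner normal to $B$ at $x_0$, take $r$ small, and place the origin so that $x_0=\frac\rho2e_n$. As $r^2=o(\rho)$, the closure of $B_r\cap\{x_n\ge\rho\}$ lies in $B$. So Lemma \ref{l4} applies with some $A>0$. It gives $u(x_0)>0$, a contradiction.

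Now place the origin at any point of $\partial\Omega$, with inner normal $e_n$. Fix a small $r_0$, independent of the point, and put $r_j=2^{-j}r_0$ and $\rho_j=r_j^{1+\theta}$. By \eqref{G}, we have $B_r\cap\{x_n>\ell\}\Subset\Omega$ for $r\le r_0$, and $d\ge\rho_0/2$ in $B_{r_0}\cap\{x_n\ge\rho_0\}$. Thus Lemma \ref{l4} applies at $r=r_0$ with
\[
A_0=\min\{u(x):d(x)\ge\rho_0/2\}>0 .
\]
Since $\rho_{j+1}\ge\rho_j/4$, it can be iterated. For small $r_0$ we have $\prod_j(1-Cr_j^{\gamma\theta})\ge1/2$. Hence $u\ge\frac12A_0b(x_n)$ in $B_{r_j}\cap\{x_n\ge\rho_j\}$ for all $j$, and in particular
\[
u(te_n)\ge\tfrac12A_0c_*t^s\qquad\text{for }0<t<r_0 .
\]
Every $x\in\Omega$ with $d(x)<r_0$ has this form, with $t=d(x)$, when the origin is a nearest boundary point. On the rest of $\Omega$ we have $u\ge A_0$.
\end{proof}

\section{Global H\"older regularity}\label{s5}

By scaling we assume, here and in the next section, that $\operatorname{diam}\Omega\le1$ and $\|f\|_{L^\infty(\Omega)}\le1$. For a continuous $u$ that vanishes outside $\Omega$, set
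\[
[u]_*=\sup_{x\in\Omega,\ h\ne0}\frac{|\Delta_hu(x)|}{|h|^s\min\{1,|h|/d(x)\}^\beta}\ \ge\ [u]_s .
\]

\begin{proof}[Proof of Theorem \ref{t3}]
We shall prove the stronger estimate
\begin{equation}\label{star}
|u|\le Cd^s,\qquad[u]_*\le C .
\end{equation}

Step 1. Boundedness. Let $B$ be a ball of radius $2$ centered in $\Omega$, and let $v=M\mathbf 1_B$. By \eqref{K}, $L_av\ge cM^{p-1}$ in $\Omega$. Test with $\varphi=(u-v)_+\in\X_0(\Omega)$ and use \eqref{mon}. This gives $cM^{p-1}\int\varphi\le\int\varphi$, so $\varphi=0$ for large $M$. The same holds for $-u$. Hence $|u|\le C$.

Step 2. Growth at the boundary. Place the origin on $\partial\Omega$, with inner normal $e_n$. Let $r_j=2^{-j}r_0$ and $\rho_j=r_j^{1+\theta}$, where $r_0$ is small. We claim that there are $A_0\ge1$ and $A_j\in[A_0,2A_0]$ with
\begin{equation}\label{ind}
u\le A_jb(x_n)\ \text{ in }B_{r_j}\cap\{x_n\ge\rho_j\},\qquad u\le8A_0\max\{|x|,r_{j+1}\}^s\ \text{ in }\R^n .
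\end{equation}
For $j=0$ this follows from Step 1, if $A_0$ is large in terms of $r_0$. Assume \eqref{ind} for some $j$. Apply Proposition \ref{cp} with $r=r_j$, $M=8A_0$ and
\[
w=u,\qquad v=A_jb(x_n+\ell),\qquad D=\Omega\cap B_r\cap\{x_n<\rho\}.
\]
Hypothesis (i) holds because $M\ge1$, and (ii) follows from \eqref{ind}. By \eqref{G}, $x_n>-\ell/2$ on $D$. This gives (iv), and also (iii) with $h=\rho e_n$ and $N=2$. The smallness required of $r_0$ does not depend on $A_0$. We obtain
\[
u\le A_jb(x_n)+10A_0r_j^{\gamma\theta}\rho_j^s\qquad\text{in }B_{r_{j+1}}.
\]
The first inequality in \eqref{ind} follows for $j+1$, with $A_{j+1}=A_j+CA_0r_j^{\gamma\theta}$. These increments add up to at most $A_0$ if $r_0$ is small. Moreover $u\le4A_0r_{j+1}^s\le8A_0r_{j+2}^s$ in $B_{r_{j+1}}$, which gives the second inequality. The claim is proved.

Thus $u\le C|x-x_0|^s$ a.e., for each $x_0\in\partial\Omega$. We use a countable dense set of boundary points, argue in the same way for $-u$, and get $|u|\le Cd^s$.

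Step 3. An a priori estimate. Suppose that $u$ is continuous. Put $M=1+[u]_s$ if $a$ is independent of $x$, and $M=1+[u]_*$ otherwise, and assume that $M<\infty$. Lemma \ref{l3}, rescaled to the ball $B_{d(x)}(x)$, gives
\[
|\Delta_hu(x)|\le CM|h|^s(|h|/d(x))^{2\beta}\qquad(x\in\Omega).
\]
We use this when $|h|\le\eps d(x)$. When $|h|>\eps d(x)$, Step 2 gives $|\Delta_hu(x)|\le C\eps^{-s}|h|^s$. Hence
\[
[u]_*\le CM\eps^\beta+C\eps^{-s-\beta}<\infty .
\]
Since $M\le1+[u]_*$, a small choice of $\eps$ yields $[u]_*\le C$.

Step 4. Coefficients independent of $x$. Take $f_j\in C_c^\infty(\R^n)$ with $|f_j|\le1$ and $f_j\to f$ a.e.\ in $\Omega$. Let $C_2$ be the bound of Step 1 for right-hand sides bounded by $2$, and let $\mathcal T$ denote truncation at the levels $\pm C_2$. By convex minimization, there is $u_j\in\X_0(\Omega)$ with
\[
L_au_j+j^{-1}\mathcal T(u_j)=f_j\qquad\text{in }\Omega.
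\]
For $j\ge C_2$ we have $|L_au_j|\le2$. So $\mathcal T(u_j)=u_j$, and $|u_j|\le C_3d^s$ by Step 2. Given $h$, let
\[
k=C_3|h|^s+j\|\nabla f_j\|_\infty|h|,\qquad\varphi=(\Delta_hu_j-k)_+ .
\]
Then $\varphi\in\X_0(\Omega\cap(\Omega-h))$, and by \eqref{mon}
\[
0\le\int(\Delta_hf_j-j^{-1}\Delta_hu_j)\varphi\le-j^{-1}\int\varphi^2 .
\]
So $\Delta_hu_j\le k$ for every $h$. As $u_j$ is bounded, it has a representative in $C^s(\R^n)$. Step 3 now gives $[u_j]_*\le C$, uniformly in $j$.

Testing with $u_j$ shows that the $u_j$ are bounded in $\X$. A subsequence converges uniformly to some $\tilde u\in\X_0(\Omega)$. The functions $g(\Delta_zu_j)$ are bounded in $L^{p/(p-1)}(\mathrm{d}\nu\dd x)$ and converge pointwise, hence weakly. Thus $\tilde u$ solves \eqref{D}, and $\tilde u=u$. This proves \eqref{star} in the present case.

Step 5. General coefficients. Let $a_j=1$ for $|z|\le1/j$ and $a_j=a$ for $|z|>1/j$. These functions satisfy \eqref{A}. Let $u_j$ solve \eqref{D} with coefficient $a_j$. Then, in $\Omega$,
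\[
L_1u_j=f+\int_{|z|>1/j}g(u_j(x)-u_j(x+z))\,(1-a(x,z))\,\nu(\mathrm{d}z),
\]
and the right-hand side is bounded for each $j$. By Step 4, $u_j$ is continuous and $[u_j]_*<\infty$. Steps 2 and 3, applied with $a_j$, give \eqref{star} for $u_j$ uniformly in $j$. We pass to the limit as in Step 4.
\end{proof}

\section{Fine boundary regularity}\label{s6}

Place the origin on $\partial\Omega$, with inner normal $e_n$. Define
\[
U(t)=u(te_n)\quad(t\ge0),\qquad U(t)=0\quad(t<0),\qquad Q=U/b\quad\text{on }(0,\infty).
\]
By Theorem \ref{t3}, $[U]_s\le C$ and $|Q|\le M_0$ for some constant $M_0\ge1$. We first show that $u$ is almost one-dimensional.

\begin{Lemma}\label{l5}
For all $x\in\R^n$ we have $|u(x)-U(x_n)|\le C|x|^{s+2\beta}$.
\end{Lemma}

\begin{proof}
We may assume that $|x|$ is small. Use Lemma \ref{l2} with $\theta=\theta_0$, $\rho=|x|$, $h=(x',0)$ and $D_0=B_r\cap\{y_n>\ell\}$. By \eqref{G}, $d\ge\ell/2$ on $D_0$ and on $D_0+h$. So the equation holds on both sets, and \eqref{star} gives \eqref{reg}. For $y\in B_r\setminus D_0$ we have $d(y),d(y+h)\le2\ell$, so we can take $\tau=C\ell^s$. At the point $x_ne_n\in B_{r/2}$ the lemma gives
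\[
|u(x)-u(x_ne_n)|\le C\rho^{s+2\beta}.
\]
If $x_n<0$, we also have $|u(x_ne_n)|\le C|x_n|^{s(1+\alpha)}$ by \eqref{G} and \eqref{star}, and $s\alpha\ge2\beta$.
\end{proof}

Next we reduce the oscillation of $Q$. The scheme is Krylov's, as in \cite{RS14,IMS20}, and the gain comes from long jumps into a set of positive measure, as in \cite{S}. The barrier is a function of $b$, chosen so that no linearization of the operator is needed. Fix $K\ge2$ with $c_*K^s\ge4$, and put $\sigma_0=s/(2\bar p)$ and $\sigma_1=\gamma\beta/2$.

\begin{Lemma}\label{l6}
There are $\eps\in(0,1/4]$, $T_0\ge3K^2$, $\bar\lambda>0$ and $C$ with the following property. Let $T\ge T_0$, $0<\lambda\le\bar\lambda$, $|A|\le10M_0$ and $0<\eta\le10M_0$. Suppose that
\begin{itemize}
\item[(a)] $Q\le A$ on $[K\lambda,T\lambda]$;
\item[(b)] $Q(t)\le A+\eta(t/\lambda)^{\sigma_0}$ for $t\ge T\lambda$;
\item[(c)] $Q\le A-\eta/2$ on at least half of $[2K^2\lambda,3K^2\lambda]$, in measure.
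\end{itemize}
Then $Q(t)\le A-\eps\eta+C\lambda^{s+\sigma_1}t^{-s}$ for $0<t\le\lambda$.
\end{Lemma}

\begin{proof}
In Steps 1 and 2 we rescale $U$, $b$ and $\mu=(\bar a\nu)_{e_n}$ so that $\lambda=1$. This preserves all the bounds on them.

Step 1. The barrier. Define $F\in C^1([0,\infty))$ by $F(0)=0$ and
\[
g(F')=g(A-\eps\eta)\ \text{ on }[0,1],\qquad g(F')=g(A+\eps\eta)\ \text{ on }[2,\infty),\qquad g(F')\text{ affine on }[1,2].
\]
Then $|F'-A|\le\eps\eta$, and $F(\xi)\ge A\xi$ for $\xi\ge4$. Let $\chi:\R\to[0,1]$ be continuous, equal to $0$ on $(-\infty,K^2]$, equal to $1$ on $[2K^2,\infty)$, and affine in between. Set
\[
V=(1-\chi)F(b)+\chi U .
\]
We have $[V]_s\le C$, and $V=(A-\eps\eta)b$ on $(-\infty,1]$. Since $b\ge4$ on $[K,\infty)$, (a) gives $V\ge U$ outside $(0,K)$. Also, $V$ satisfies \eqref{breg} for $0<t<K$.

Put $\Gamma=(|A|+\eta)^{p-2}\eta$ and $\eps'=\eps+\eps^{p-1}$. By \eqref{g},
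\begin{equation}\label{gg}
|g(A+\tau\eta)-g(A)|\le C\Gamma(|\tau|+|\tau|^{p-1})\quad(\tau\in\R),\qquad g(A)-g(A-\eta/4)\ge c\Gamma .
\end{equation}
In particular, $g(F')$ is Lipschitz with constant $C\Gamma\eps'$, and it differs from $g(A)$ by at most $C\Gamma\eps'$.

Step 2. $V$ is a supersolution in $(0,K)$. For $x\in(0,K)$ and $y\in\R$, write
\[
V(y)-V(x)=m(x,y)\,(b(y)-b(x)),\qquad P(x)=g\big(F'(b(x))\big).
\]
If $b(y)=b(x)$, then $y<K^2$ and $V(y)=V(x)$, and we set $m=F'(b(x))$. Let $0\le\varphi\in C_c^\infty(0,K)$. As $P$ is a Lipschitz function of $b$, the product $P\varphi$ is an admissible test function, and $\E^\mu(b,P\varphi)=0$. Subtracting this from $\E^\mu(V,\varphi)$ and using symmetry, we find $\E^\mu(V,\varphi)=\int I\varphi$, where
\[
I(x)=\int\big[P(x)-g(m(x,y))\big]\,g(b(y)-b(x))\,\mu(\mathrm{d}y-x).
\]
The estimates below, and the boundedness of $m$, show that this integral converges absolutely and uniformly in $x$.

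First let $y\le K^2$. By the mean value theorem, $m=F'(\xi)$ for some $\xi$ between $b(x)$ and $b(y)$. So the integrand is at most $C\Gamma\eps'|b(y)-b(x)|^p$ in absolute value, and it vanishes if $x,y\le1$. If $x\ge1/2$, then $|b(y)-b(x)|\le C\min\{1,|y-x|^{s+\beta}\}$ by \eqref{breg}. If $x<1/2$, only $y>1$ matters. In both cases \eqref{mom} shows that this region contributes at least $-C\Gamma\eps'$.

Now let $y>K^2$, so that $b(y)\ge c_*K^{2s}\ge4b(x)$. Write $V(y)=(A+\delta\eta)b(y)$ and $V(x)=(A+\delta'\eta)b(x)$, where $|\delta'|\le\eps$. Then
\[
m=A+\eta\,\frac{\delta\,b(y)-\delta'b(x)}{b(y)-b(x)} .
\]
By (a), $\delta\le\eps$ for $y\le T$. By (b), $\delta\le y^{\sigma_0}$ for $y>T$. By (c), $\delta\le-1/2$ on a set $G\subset[2K^2,3K^2]$ with $|G|\ge K^2/2$. In these three cases we get, respectively,
\[
m\le A+3\eps\eta,\qquad m\le A+3y^{\sigma_0}\eta,\qquad m\le A-\eta/4 .
\]
By \eqref{gg}, the bracket in $I$ is then at least $-C\Gamma\eps'$, $-C\Gamma y^{s/2}$ and $\Gamma(c-C\eps')$, respectively. The factor $g(b(y)-b(x))$ lies between $c$ and $y^{s(p-1)}$, and $\mu(G-x)\ge c$ by \eqref{K2}. Using \eqref{mom} once more, we arrive at
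\[
I(x)\ge\Gamma\big(c-C\eps'-CT^{-s/2}\big)\ge0,
\]
provided that $\eps$ is small and $T_0$ is large.

Step 3. Comparison. We return to the original scale. Apply Proposition \ref{cp} with $\theta=\beta$, $\rho=K\lambda$, a large constant $M$, and
\[
w=u,\qquad v=V(x_n)+C_4(r^{s+2\beta}+\ell^s),\qquad D=B_r\cap\{\ell<x_n<\rho-\ell\}.
\]
By \eqref{G}, $D\subset\Omega$. By Step 2 and \eqref{lift}, $L_{\bar a}v\ge0$ in $D$. For $x\in B_r\setminus D$, the number $x_n$ is within distance $\ell$ of the set $\R\setminus(0,\rho)$, on which $U\le V$. So Lemma \ref{l5} gives $w\le v$ in $B_r\setminus D$, if $C_4$ is large. Everywhere, $w-v\le C|x|^s$. Hypothesis (iii) holds with $h=\rho e_n$ and $N=1$, and (iv) follows from \eqref{breg} for $V$.

Since $r^{s+2\beta}\le r^\beta\rho^s$ and $r\le\rho^{1/2}$, we conclude that
\[
U(t)\le V(t)+C\lambda^{s+\sigma_1}=(A-\eps\eta)b(t)+C\lambda^{s+\sigma_1}\qquad\text{for }0<t\le\lambda .
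\]
Divide by $b(t)\ge c_*t^s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Step 1. The expansion. Fix $T\ge T_0$ with $T^{\sigma_0}\ge8/\eps$ and $T^{\sigma_1}\ge2$. For a small $\lambda_0\le\bar\lambda$, put
\[
\lambda_j=\lambda_0T^{-j},\qquad\eta_j=2M_0(1-\eps/4)^j,\qquad I_0=[\lambda_0,\infty),\qquad I_j=[\lambda_j,\lambda_{j-1}]\quad(j\ge1).
\]
We construct numbers $A_j^\pm$, starting from $A_0^\pm=\pm M_0$, such that
\[
A_j^-\le Q\le A_j^+\ \text{ on }I_j,\qquad A_j^+-A_j^-=\eta_j,\qquad|A_{j+1}^\pm-A_j^\pm|\le\eps\eta_j .
\]
The last condition implies $|A_j^\pm|\le9M_0$.

Suppose that the numbers are known for $j\le k$. Let $t\in I_{k-i}$ with $1\le i\le k$. Then $t\ge T^i\lambda_k$, and
\[
Q(t)\le A_k^++i\,\eta_{k-i}\le A_k^++4^i\eta_k\le A_k^++\tfrac\eps2\,\eta_k(t/\lambda_k)^{\sigma_0}.
\]
The symmetric lower bound holds with $A_k^-$. Exchanging $u$ and $-u$ if necessary, we may assume that $Q\le A_k^+-\eta_k/2$ on at least half of $[2K^2\lambda_k,3K^2\lambda_k]$. We apply Lemma \ref{l6} twice, with $\lambda=\lambda_k$:
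\[
\text{to }u\text{ with }(A,\eta)=(A_k^+,\eta_k),\qquad\text{to }-u\text{ with }(A,\eta)=\big(-A_k^-+\tfrac\eps4\eta_k,\ \tfrac\eps2\eta_k\big).
\]
In the second application, (a) and (c) hold because $-Q\le-A_k^-=A-\eta/2$ on $I_k$. We get
\[
A_k^--\tfrac\eps4\eta_k-CT^s\lambda_k^{\sigma_1}\le Q\le A_k^+-\eps\eta_k+CT^s\lambda_k^{\sigma_1}\qquad\text{on }I_{k+1}.
\]
Since $T^{\sigma_1}\ge2$, a small choice of $\lambda_0$ ensures that $CT^s\lambda_k^{\sigma_1}\le\eps\eta_k/4$ for all $k$. So we can take
\[
A_{k+1}^-=A_k^--\tfrac\eps2\eta_k,\qquad A_{k+1}^+=A_k^+-\tfrac{3\eps}4\eta_k .
\]

The sequences $A_j^\pm$ converge to a common limit $q$, and $|Q-q|\le C\eta_j$ on $I_j$. Hence $|Q(t)-q|\le Ct^\sigma$ for all $t>0$, with some $\sigma\in(0,2\beta]$. Together with Lemma \ref{l5}, this proves (a).

Step 2. The quotient. Under the hypotheses of (b), the measure $(\bar a\nu)_e$ is a multiple of $|t|^{-1-sp}\dd t$. By \cite[Lemma 3.1]{IMS16} and \eqref{lift}, we may take $b=t_+^s$ at every boundary point. Let $v=u/d^s$, which is bounded. Since $\sigma\le s\alpha$, part (a) and \eqref{G} give
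\begin{equation}\label{quo}
|v(x)-q(x_0)|\le C|x-x_0|^{s+\sigma}d(x)^{-s}\qquad(x\in\Omega,\ x_0\in\partial\Omega).
\end{equation}
Let $x,y\in\Omega$ with $\delta=|x-y|^{1/2}$ small. If $d(x)\ge\delta$, then $|v(x)-v(y)|\le C\delta^s$, because $u$ and $d^s$ belong to $C^s(\R^n)$.

If $d(x)<\delta$, let $x^*,y^*$ be nearest boundary points to $x,y$. By \eqref{quo}, $|v(x)-q(x^*)|+|v(y)-q(y^*)|\le C\delta^\sigma$. Let $\hat x$ be the point at distance $\delta$ from $x^*$ on the inner normal. Then $d(\hat x)\ge\delta/2$ and $|\hat x-y^*|\le C\delta$. Using \eqref{quo} at $\hat x$, with both $x^*$ and $y^*$, we get $|q(x^*)-q(y^*)|\le C\delta^\sigma$.

In both cases $|v(x)-v(y)|\le C|x-y|^{\sigma/2}$. This proves (b), after renaming $\sigma$.
\end{proof}

\section{Appendix}

The following example shows that the profile in Theorem \ref{t4}(a) cannot in general be replaced by $t_+^s$. For $p=2$ this was observed in \cite{RW}.

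\begin{exmp}\label{ex}
Let $n=1$, $\Omega=(0,1)$, $a=1$, $f=1$ and
\[
\nu=\big(2+\cos(\tau\log|t|)\big)|t|^{-1-sp}\dd t .
\]
We claim that, for a suitable $\tau>0$, the quotient $u(x)/x^s$ has no limit as $x\to0^+$.

Set $\Theta(t)=g(1-(1+t)^s)+g(1-(1-t)_+^s)$ for $t>0$. This function is not identically zero. It is $O(t^p)$ at $0$ and $O(t^{s(p-1)})$ at infinity. By the uniqueness theorem for the Fourier transform in the variable $\log t$, we can choose $\tau>0$ with
\begin{equation}\label{mel}
\int_0^\infty\Theta(t)\,t^{-1-sp+i\tau}\dd t\ne0 .
\end{equation}
Suppose that $u(x)/x^s\to q$. Testing with the negative part of $u$ shows that $u\ge0$, so $q>0$ by Theorem \ref{t2}. The measure $\nu$ is invariant under scaling by $\lambda_j=\exp(-2\pi j/\tau)$. The functions $\lambda_j^{-s}u(\lambda_jx)$ have bounded $C^s$ seminorms, converge locally uniformly to $qx_+^s$, and solve the equation on $(0,1/\lambda_j)$ with right-hand side $\lambda_j^s$. Passing to the limit, we find for all $x>0$
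\[
0=L_1(x_+^s)=x^{-s}\int_0^\infty\Theta(t)\big(2+\cos(\tau\log(xt))\big)t^{-1-sp}\dd t .
\]
This contradicts \eqref{mel}.
\end{exmp}

\end{document}
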